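\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ds}{\,d\sigma_\psi}

\title[Stable hypersurfaces for log-convex densities]{Stable constant weighted mean curvature hypersurfaces for radial log-convex densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\R^{m+1}$ carry an arbitrary smooth radial log-convex density. We show that for $m\ge3$ a closed, connected, two-sided immersed hypersurface with constant weighted mean curvature is a round sphere if it is stable, or merely has Morse index at most $m-2$. The sphere is centered at the origin unless it lies in a ball on which the density is constant. For every $m\ge1$ the same conclusion holds for embedded hypersurfaces, with no stability assumption, and for boundaries of local minimizers of the isoperimetric problem. The embedded case proves a conjecture of Johne and Silini in Euclidean space.
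\end{abstract}

\maketitle

\section{Introduction}

The isoperimetric problem in $\R^{m+1}$ with density $e^\psi$ is to minimize the weighted perimeter $P_\psi(E)=\int_{\partial^*E}e^\psi d\sigma$ among sets of given weighted volume $\Vol_\psi(E)=\int_Ee^\psi dx$. Throughout, $\psi$ is smooth on $\R^{m+1}$ and radial, and $\psi',\psi''$ denote its derivatives in $r=|x|$. Rosales--Ca\~nete--Bayle--Morgan \cite{RCBM} showed that the spheres centered at the origin are all stable exactly when $\psi$ is convex. Brakke conjectured that centered balls are then minimizers, and Chambers \cite{Chambers} proved this.

Less is known about critical points and local minimizers. The critical points are the hypersurfaces with constant weighted mean curvature,
\begin{equation}\label{eq:cwmc}
H_\psi:=H+\ip{\overline\nabla\psi}{\nu}=\lambda,\qquad\lambda\in\R.
\end{equation}
For constant density, the closed embedded ones are spheres by Alexandrov \cite{Alexandrov}, and the closed stable immersed ones are spheres by Barbosa--do Carmo \cite{BdC}. Recently Bai--Xia \cite{BX} treated the anti-Gaussian density $\psi=|x|^2/4$. They proved that for $m\ge2$ the closed stable immersed solutions of \eqref{eq:cwmc} are centered spheres, and that local minimizers are centered balls. Stability cannot simply be dropped, since Qi \cite{Qi} has constructed non-round immersed solutions.

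For embedded hypersurfaces, Bai--Xia \cite{BX1,BX2} and Johne--Silini \cite{JS} obtained Alexandrov-type theorems under a third-order differential inequality for $\psi$. This inequality is stronger than convexity and fails, for example, for $\psi=\sqrt{1+r^2}$. Johne and Silini raised the conjecture that convexity is enough.

In this paper we assume only that $\psi$ is convex, so that $\psi'$ is nonnegative and nondecreasing. Put
\[
R_0:=\sup\{r\ge0:\psi'(r)=0\}\in[0,\infty].
\]
We call a round sphere \emph{standard} if it is centered at the origin or is contained in $\{|x|\le R_0\}$, where the density is constant. If $R_0=0$, as in the anti-Gaussian space, only centered spheres are standard. We write $\Ind(\Sigma)$ for the Morse index without volume constraint, so a stable hypersurface has $\Ind(\Sigma)\le1$. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $m\ge3$ and let $\psi$ be radial and convex. For a smooth, closed, connected, two-sided immersed hypersurface $x:\Sigma^m\to\R^{m+1}$ with constant weighted mean curvature, the following are equivalent:
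\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Sigma$ is stable;
\item $\Ind(\Sigma)\le m-2$;
\item $x$ is an embedding;
\item $x$ is a diffeomorphism onto a standard sphere.
\end{enumerate}
\end{theorem}

Thus every other closed solution has index at least $m-1$. For $m\ge4$ this strengthens \cite{BX} even in the anti-Gaussian space. The implication from (iii) to (iv) holds in all dimensions, which proves the conjecture of Johne and Silini in Euclidean space.

\begin{theorem}\label{thm:alex}
Let $m\ge1$ and let $\psi$ be radial and convex. Every smooth, closed, connected, embedded hypersurface in $\R^{m+1}$ with constant weighted mean curvature is a standard sphere.
\end{theorem}

A set $E$ with $0<\Vol_\psi(E)<\infty$ and $P_\psi(E)<\infty$ is a \emph{local minimizer} if, for some $\varepsilon>0$, we have $P_\psi(E)\le P_\psi(E')$ whenever $\Vol_\psi(E')=\Vol_\psi(E)$ and $\Vol_\psi(E\triangle E')<\varepsilon$.

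\begin{theorem}\label{thm:local}
Let $m\ge1$ and let $\psi$ be radial and convex. Every local minimizer is, up to a null set, a ball bounded by a standard sphere.
\end{theorem}

Since minimizers exist \cite{MP}, this contains Chambers' theorem, which we do not use. For immersed surfaces in $\R^3$ our result is partial.

\begin{theorem}\label{thm:surface}
Let $\psi$ be radial and convex on $\R^3$, and let $\Sigma$ be a stable, smooth, closed, connected, two-sided immersed surface with constant weighted mean curvature. Then $\Sigma$ is a standard sphere if
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Sigma$ has genus zero, or
\item $0<\psi'\le r\psi''\le\frac43\psi'$ for all $r>0$.
\end{enumerate}
\end{theorem}

The anti-Gaussian density satisfies (b), so these theorems contain the main theorem of \cite{BX}. The case we leave open is that of stable non-embedded surfaces of positive genus in $\R^3$, for densities that do not satisfy (b).

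Let us describe the proof. The test function of \cite{BX} comes from the Minkowski formula, and we can control its second variation only under a restriction such as (b). For general $\psi$ we use two different arguments.

The first shows that low index forces embeddedness. For a subspace $F\subset\R^{m+1}$, let $x_F$ be the projection of $x$ to $F$, and let $\zeta$ be the projection of $\nu$ to $F\cap x_F^\perp$. For every radial density, the second variations of the components of $\Phi_F=|x_F|\zeta$ add up to
\[
-\int_\Sigma\bigl[(\dim F-3)|\zeta|^2+|\zeta|^4\bigr]\ds .
\]
A topological argument provides an $F$ for which these components are admissible, and then $\zeta=0$. From this we deduce that $\Sigma$ is a hypersurface of revolution and that $|x|$ is monotone along its profile curve.

The second argument is a reflection. Moving planes in a fixed direction do not give the needed sign for the density term in \eqref{eq:cwmc}. We move the planes in all directions at once and stop at the first contact. The direction is then extremal too, and this supplies the sign.

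Several ingredients have antecedents. The components of $\Phi_F$ are normal parts of conformal fields of the spheres in $F$, and summing second variations over such fields goes back to Lawson--Simons \cite{LS}. A recent trace argument in an isoperimetric problem is due to Kalaj \cite{Kalaj}. Pacella--Weth \cite{PW} combined index bounds with the Borsuk--Ulam theorem to prove symmetry for semilinear equations under a convexity assumption. Reflection in all planes outside a ball was used for geometric flows by Chow--Gulliver \cite{CG} and Feldman--Kim \cite{FK}. We encode it by a two-point function, in the spirit of Andrews \cite{Andrews}. Theorem \ref{thm:surface}(a) uses the nodal argument of Ros--Souam \cite{RS}, and Theorem \ref{thm:surface}(b) adapts the computation of \cite{BX}.

Section \ref{sec:prelim} fixes the notation. Section \ref{sec:sym} contains the symmetry argument, and Section \ref{sec:alex} the proof of Theorem \ref{thm:alex}. The other three theorems are proved in Section \ref{sec:proof}. Appendix \ref{app} shows that local minimizers are bounded.

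\section{Preliminaries for hypersurfaces with radial density}\label{sec:prelim}

Let $x:\Sigma^m\to\R^{m+1}$ be a closed, connected immersed hypersurface with unit normal $\nu$, satisfying \eqref{eq:cwmc}. We set $A(X,Y)=\ip{\overline\nabla_X\nu}{Y}$, $H=\operatorname{tr}A$ and $d\sigma_\psi=e^\psi d\sigma$. The Jacobi operator and the second variation form are
\begin{align*}
Lf&=\Delta f+\ip{\nabla\psi}{\nabla f}+qf,\qquad q:=|A|^2-\overline\nabla^2\psi(\nu,\nu),\\
Q(f)&=\int_\Sigma\bigl(|\nabla f|^2-qf^2\bigr)\ds;
\end{align*}
see \cite{RCBM}. For smooth $f$ we have $Q(f)=-\int_\Sigma fLf\ds$. For a map with values in a Euclidean space, $Q$ denotes the sum over its components in an orthonormal basis.

We say that $\Sigma$ is \emph{stable} if $Q(f)\ge0$ whenever $\int_\Sigma f\ds=0$. The index $\Ind(\Sigma)$ is the largest dimension of a space of functions on which $Q$ is negative definite. By approximation, Lipschitz functions may be used in both definitions.

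A standard sphere of radius $R$ has constant $H_\psi>0$ with respect to its outer normal. On it the density is constant and $q\le m/R^2$, which is the first nonzero eigenvalue of the Laplacian. Hence standard spheres are stable.

\begin{lemma}\label{lem:jacobi}
We have $L(x\wedge\nu)=0$ and $L\ip{x}{\nu}=H-\psi''\ip{x}{\nu}$.
\end{lemma}

\begin{proof}
Since $H_\psi$ is constant, its derivative under a variation with velocity $X$ is $-L\ip{X}{\nu}$. Rotations about the origin preserve $H_\psi$, which gives the first identity. The dilated immersion $tx$ has weighted mean curvature $H/t+\ip{\overline\nabla\psi(tx)}{\nu}$, and differentiating at $t=1$ gives the second.
\end{proof}

Note that $|x\wedge\nu|=|x^\top|$, so the zeros of $x\wedge\nu$ are the critical points of $|x|^2$. If $x\wedge\nu\equiv0$, then $x$ is a covering of a centered sphere, and so a diffeomorphism onto it when $m\ge2$.

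\section{Symmetry of hypersurfaces of low index}\label{sec:sym}

Convexity of $\psi$ is not used in this section. For a subspace $F\subset\R^{m+1}$, a subscript $F$ denotes orthogonal projection to $F$. Put $\rho=|x_F|$, and on $\Sigma_F:=\{\rho>0\}$ put
\[
\theta=\frac{x_F}{\rho},\qquad \zeta=\nu_F-\ip{\nu}{\theta}\theta,\qquad \Phi_F=\rho\,\zeta .
\]
Let $\dim F\ge3$. The map $x_F$ has rank at least $2$ everywhere, so $\{\rho=0\}$ is locally contained in a submanifold of codimension two. Hence $\Sigma_F$ is connected and has full measure.

We set $\Phi_F=0$ where $\rho=0$. The matrix function $y\mapsto|y|I-y\otimes y/|y|$ is Lipschitz. Therefore $\Phi_F:\Sigma\to F$ is Lipschitz, and it depends continuously on $F$.

\begin{proposition}\label{prop:key}
If $d=\dim F\ge3$, then
\[
Q(\Phi_F)=-\int_\Sigma\bigl[(d-3)|\zeta|^2+|\zeta|^4\bigr]\ds .
\]
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_F$ and $\omega=x_F\wedge\nu_F=\theta\wedge\Phi$. Then $|\omega|=|\Phi|$, and $Q(\omega)=0$ by Lemma \ref{lem:jacobi}. So
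\[
Q(\Phi)=Q(\Phi)-Q(\omega)=\int_\Sigma\bigl(|\nabla\Phi|^2-|\nabla\omega|^2\bigr)\ds .
\]
Let a subscript $i$ denote differentiation along the vector $e_i$ of an orthonormal tangent frame. Since $\ip{\theta}{\Phi}=0$, we have $\ip{\theta}{\Phi_i}=-\ip{\theta_i}{\Phi}$. The two terms of $\omega_i=\theta_i\wedge\Phi+\theta\wedge\Phi_i$ are orthogonal, because $\theta$ is orthogonal to $\theta_i$ and to $\Phi$. Thus
\[
|\omega_i|^2=|\Phi_i|^2+|\theta_i|^2|\Phi|^2-2\ip{\theta_i}{\Phi}^2 .
\]
Now $\rho\theta_i$ and $\zeta$ are the projections of $e_i$ and $\nu$ to the $(d-1)$-dimensional space $F\cap\theta^\perp$. Hence
\[
\rho^2\sum_i|\theta_i|^2=d-1-|\zeta|^2,\qquad
\sum_i\ip{\theta_i}{\Phi}^2=\sum_i\ip{e_i}{\zeta}^2=|\zeta|^2-|\zeta|^4 .
\]
It follows that $|\nabla\omega|^2-|\nabla\Phi|^2=(d-3)|\zeta|^2+|\zeta|^4$.
\end{proof}

To choose $F$ we use a known fact of Borsuk--Ulam type; compare \cite{ZV}.

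\begin{lemma}\label{lem:top}
Let $G$ be a Euclidean space of dimension $d+k$. Let $s_1,\dots,s_k$ be continuous maps from the Grassmannian of $d$-planes in $G$ to $G$, with $s_j(F)\in F$ for all $F$. Then $s_1,\dots,s_k$ have a common zero.
\end{lemma}

\begin{proof}
The $s_j$ form a section of the sum of $k$ copies of the tautological bundle. Its rank $dk$ is the dimension of the base, so it suffices to show that its Euler number modulo $2$ is nonzero. Fix orthonormal vectors $b_1,\dots,b_k\in G$. The section $F\mapsto((b_1)_F,\dots,(b_k)_F)$ vanishes only at $F_0=\{b_1,\dots,b_k\}^\perp$. Its derivative there sends $T\in\operatorname{Hom}(F_0,F_0^\perp)$ to $(T^*b_1,\dots,T^*b_k)$, and this is an isomorphism.
\end{proof}

We call $F$ a \emph{symmetry subspace} if $x_F\wedge\nu_F\equiv0$ on $\Sigma$, that is, if the fields $Kx$ with $K\in\mathfrak{so}(F)$ are tangent to $\Sigma$. Proposition \ref{prop:key} shows that
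\begin{equation}\label{eq:criterion}
\dim F\ge3\ \text{ and }\ Q(\Phi_F)\ge0\quad\Longrightarrow\quad F\text{ is a symmetry subspace.}
\end{equation}
Let $F_1,\dots,F_l$ be mutually orthogonal symmetry subspaces of dimension at least $3$. The corresponding tangent fields integrate to an isometric action of the compact group $\Gamma=\prod_i\operatorname{Spin}(F_i)$ on $\Sigma$. The maps $x$ and $\nu$ are equivariant, and $Q$ and $d\sigma_\psi$ are invariant.

\begin{lemma}\label{lem:dichotomy}
Suppose that $x\wedge\nu\not\equiv0$, and let $F$ be one of the $F_i$. Then at least one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a $\Gamma$-invariant function $f$ such that $f\theta$ is Lipschitz on $\Sigma$ and $Q(f\ip{\theta}{v})<0$ for all $v\in F\setminus\{0\}$.
\item There is a unit vector $e\perp F$ such that $e^\perp$ is a symmetry subspace, and $x\wedge\nu$ has no zero in $\Sigma_F$.
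\end{enumerate}
\end{lemma}

\begin{proof}
Here $\zeta=0$, so $|\nabla\theta|^2=(d-1)/\rho^2$ with $d=\dim F$. Let $\mathcal V$ be the space of locally Lipschitz functions $f$ on $\Sigma_F$ for which $|\nabla f|+|f|/\rho$ is bounded. For $f\in\mathcal V$ the map $f\theta$, extended by zero, is Lipschitz on $\Sigma$, and
\[
Q_F(f):=Q(f\theta)=\int_\Sigma\Bigl[|\nabla f|^2+\Bigl(\frac{d-1}{\rho^2}-q\Bigr)f^2\Bigr]\ds .
\]

Suppose first that $Q_F(f)<0$ for some $f\in\mathcal V$. Replacing $f$ by its quadratic mean $(\int_\Gamma f^2\circ g\,dg)^{1/2}$ does not increase $Q_F$, so we may take $f$ invariant. The quadratic form $v\mapsto Q(f\ip{\theta}{v})$ on $F$ is then rotation invariant and has negative trace. This gives (a).

Suppose now that $Q_F\ge0$ on $\mathcal V$. Since $\zeta=0$, the map
\[
W:=\rho\nu-\ip{\nu}{\theta}x
\]
takes values in $F^\perp$. For $b\in F^\perp$ put $W_b=\ip{W}{b}$. Then
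\[
W_b\,\theta=\ip{\nu}{b}x_F-\ip{x}{b}\nu_F .
\]
The right side is smooth on $\Sigma$ and is annihilated by $L$. Hence $W_b\in\mathcal V$ and $Q_F(|W_b|)=Q_F(W_b)=0$. So $|W_b|$ minimizes $Q_F$, and it is a nonnegative weak solution of $Lf=(d-1)\rho^{-2}f$ on the connected set $\Sigma_F$. By the strong maximum principle, $W_b$ vanishes either everywhere or nowhere in $\Sigma_F$.

Since $x\wedge\nu\not\equiv0$, there is a point $p$ with $W(p)\ne0$. Put $e=W(p)/|W(p)|$. Taking first $b\perp e$ and then $b=e$, we find $W=fe$ with $f>0$. Thus $\rho\nu=\ip{\nu}{\theta}x+fe$ on $\Sigma_F$. Projecting to $e^\perp$ shows that $e^\perp$ is a symmetry subspace. Moreover $\rho\,x\wedge\nu=f\,x\wedge e\ne0$ on $\Sigma_F$. This gives (b).
\end{proof}

\begin{lemma}\label{lem:embed}
Let $m\ge2$. Suppose that $e^\perp$ is a symmetry subspace and that $x$ maps every critical point of $|x|^2$ to the axis $\R e$. Then $x$ is an embedding.
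\end{lemma}

\begin{proof}
Since $|x|^2$ has critical points, some point $p$ is mapped to the axis. Every such point is fixed by the flows of the rotation fields, so $\nu=\pm e$ there. For $m\ge3$ let $\Gamma=\operatorname{Spin}(e^\perp)$. For $m=2$, the time-$2\pi$ map $\tau$ of the rotation flow satisfies $x\circ\tau=x$ and $\tau(p)=p$. As $x$ is locally injective, $\tau$ is the identity, and we let $\Gamma=SO(2)$.

Let $P$ be a $2$-plane containing the axis. Along $x^{-1}(P)$ we have $\nu\in P$. So $x$ is transversal to $P$, and $x^{-1}(P)$ is a union of closed curves whose images cross the axis orthogonally wherever they meet it. Let $\gamma$ be an arc of $x^{-1}(P)$ from $p$ to the next point mapped to the axis. In the interior of $\gamma$ the vector $x^\top$ is nonzero and lies in $P$, so it is tangent to $\gamma$. Hence $|x|$ is strictly monotone along $\gamma$. Therefore $x(\gamma)$ is a simple arc in a half-plane, and rotating it gives a topological $m$-sphere $S$.

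The set $\Gamma\gamma$ is compact. It is also open: at interior points of $\gamma$ the orbits are $(m-1)$-dimensional and transversal to $\gamma$, and at the endpoints $\Gamma$ acts transitively on tangent directions. So $\Sigma=\Gamma\gamma$ and $x(\Sigma)=S$. A locally injective map between closed $m$-manifolds is a covering, and $S$ is simply connected. Thus $x$ is injective.
\end{proof}

\begin{proposition}\label{prop:embed}
If $m\ge3$ and $\Ind(\Sigma)\le m-2$, then $x$ is an embedding.
\end{proposition}

\begin{proof}
We may assume $x\wedge\nu\not\equiv0$. We claim that some hyperplane is a symmetry subspace. Suppose not. Choose mutually orthogonal symmetry subspaces $F_1,\dots,F_l$ of dimension at least $3$, with $l\ge0$, such that $G=(F_1\oplus\dots\oplus F_l)^\perp$ contains no symmetry subspace of dimension at least $3$.

Alternative (a) of Lemma \ref{lem:dichotomy} holds for each $F_i$. It gives a space $N_i$ of functions, of dimension $\dim F_i$, on which $Q$ is negative definite. Let $N_0$ be the span of the $\Gamma$-invariant eigenfunctions of $-L$ with negative eigenvalue, and let $u_1,\dots,u_k$ be a basis of $N_0$. Then $Q\ge0$ on the invariant functions that are orthogonal to $N_0$ in $L^2(d\sigma_\psi)$.

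Averaging over $\operatorname{Spin}(F_i)$ annihilates $N_i$ and fixes the elements of every other $N_j$. So $N_0,\dots,N_l$ are mutually $Q$-orthogonal, and
\[
k+\sum_i\dim F_i\le\Ind(\Sigma)\le m-2 .
\]
This says that $d:=\dim G-k\ge3$. By Lemma \ref{lem:top} there is a $d$-plane $F\subset G$ with $\int_\Sigma u_j\Phi_F\ds=0$ for $j=1,\dots,k$. The components of $\Phi_F$ are $\Gamma$-invariant, because $\Gamma$ acts trivially on $G$. Hence $Q(\Phi_F)\ge0$, and $F$ is a symmetry subspace by \eqref{eq:criterion}. This contradicts the choice of $G$ and proves the claim.

Now apply Lemma \ref{lem:dichotomy} to the family consisting of one symmetry hyperplane. Alternative (a) would give $\Ind(\Sigma)\ge m$. So (b) holds, and Lemma \ref{lem:embed} applies.
\end{proof}

\section{An Alexandrov-type theorem}\label{sec:alex}

In this section $m\ge1$ and $\psi$ is convex. The hypersurface $\Sigma=\partial\Omega$ is connected, $\Omega$ is a bounded open set, and $\nu$ is the outer normal. Define
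\begin{equation}\label{eq:a}
a:=\sup\Bigl\{\frac{|x|^2-|y|^2}{2|x-y|}:\ x\in\overline\Omega,\ y\notin\Omega,\ x\ne y\Bigr\}.
\end{equation}
The quotient equals $\ip{\frac{x+y}2}{\frac{x-y}{|x-y|}}$ and is positive only if $|y|<|x|$, so $a$ is finite. If $a\le0$, then $|x|$ is constant on $\Sigma$ and Theorem \ref{thm:alex} holds. We assume from now on that $a>0$. By definition,
\[
Z(x,y):=2a|x-y|-|x|^2+|y|^2\ge0\qquad\text{for }x\in\overline\Omega,\ y\notin\Omega .
\]
Given a unit vector $e$, let $x^*=x-2(\ip{x}{e}-a)e$ be the reflection of $x$ in the plane $\{\ip{\cdot}{e}=a\}$.

\begin{lemma}\label{lem:reflect}
Let $e$ be any unit vector.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $x\in\overline\Omega$ and $\ip{x}{e}>a$, then $x^*\in\overline\Omega$. If also $x^*\notin\Omega$, then $x,x^*\in\Sigma$ and
\begin{equation}\label{eq:normals}
x=ae+R\nu(x),\qquad x^*=ae+R\nu(x^*),\qquad R=|x-ae|>0 .
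\end{equation}
\item If $x\in\Sigma$ and $\ip{x}{e}\ge a$, then $\ip{\nu(x)}{e}\ge0$. If the first inequality is strict, so is the second.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $t>0$ the pair $(x,x-te)$ has quotient $\ip{x}{e}-t/2$. So $x-te\in\Omega$ for $0<t<2(\ip{x}{e}-a)$, and hence $x^*\in\overline\Omega$. If $x^*\notin\Omega$, then $Z$ attains its minimum $0$ at $(x,x^*)$. Its partial gradients there are the nonzero vectors $-2(x-ae)$ and $2(x^*-ae)$. So both points lie on $\Sigma$, the first gradient is an inner normal, and the second is an outer normal.

(ii) If $\ip{\nu(x)}{e}<0$, then $x+te\in\Omega$ for small $t>0$. The pair $(x+te,x)$ has quotient $\ip{x}{e}+t/2>a$, which is impossible. If $\ip{x}{e}>a$, this applies to all unit vectors near $e$, so $\ip{\nu(x)}{e}>0$.
\end{proof}

\begin{lemma}\label{lem:contact}
There are a unit vector $e$ and a point $p\in\Sigma$ such that either
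\begin{enumerate}[label=\textup{(\Roman*)}]
\item $\ip{p}{e}>a$ and $p^*\in\Sigma$, or
\item $\ip{p}{e}=a$ and $\ip{\nu(p)}{e}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a maximizing sequence in \eqref{eq:a} with $x_j\to p$, $y_j\to p'$ and $(x_j-y_j)/|x_j-y_j|\to e$. Then $\ip{p+p'}{e}=2a$. If $p\ne p'$, then $\ip{p}{e}>a$ and $p'=p^*$, and Lemma \ref{lem:reflect}(i) gives (I).

If $p=p'$, then $p\in\Sigma$ and $\ip{p}{e}=a$. The signed distance to $\Sigma$ is nonpositive at $x_j$ and nonnegative at $y_j$. Its difference quotients give $\ip{\nu(p)}{e}\le0$ in the limit, and Lemma \ref{lem:reflect}(ii) gives (II).
\end{proof}

Fix this $e$. Call any $p\in\Sigma$ satisfying (I) or (II) a \emph{contact point}, and put $\Sigma_+=\{x\in\Sigma:\ip{x}{e}>a\}$. Write $\tilde x=x-2ae$. Then $x^*$ is the mirror image of $\tilde x$ in $e^\perp$. As $\psi$ is radial, the reflected hypersurface $\Sigma^*$ has weighted mean curvature $\lambda-D(x)$ at $x^*$, where
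\[
D(x):=\ip{\overline\nabla\psi(x)-\overline\nabla\psi(\tilde x)}{\nu(x)} .
\]
The next estimate is where convexity enters.

\begin{proposition}\label{prop:sign}
Let $p$ be a contact point. For all $x\in\Sigma_+\setminus\{p\}$ near $p$ we have $D(x)\ge0$, with equality only if $|x|\le R_0$.
\end{proposition}

\begin{proof}
Put $r=|x|$, $\tilde r=|\tilde x|$, $\alpha=\ip{x}{\nu(x)}/r$ and $\tilde\alpha=\ip{\tilde x}{\nu(x)}/\tilde r$. For the points considered we have $0<\tilde r<r$. Also $\alpha>0$, by Lemma \ref{lem:reflect}(ii) for the direction $x/r$. Since $0\le\psi'(\tilde r)\le\psi'(r)$,
\[
D=\psi'(r)\alpha-\psi'(\tilde r)\tilde\alpha\ge\psi'(r)\bigl(\alpha-\max\{\tilde\alpha,0\}\bigr).
\]
It is therefore enough to prove that $\alpha>\tilde\alpha$.

\emph{Case (II).} Write $x/r-\tilde x/\tilde r=\delta e'$ with $\delta\ge0$ and $|e'|=1$. As $x\to p$, we have $r-\tilde r\to0$ and $\delta\to2a/|p|>0$. Moreover $\ip{x}{e'}=r\delta/2$ and
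\[
4a^2=|x-\tilde x|^2=(r-\tilde r)^2+r\tilde r\delta^2 .
\]
So, near $p$,
\[
4\ip{x}{e'}^2-4a^2=(r-\tilde r)\bigl(r\delta^2-(r-\tilde r)\bigr)>0 .
\]
Lemma \ref{lem:reflect}(ii) for the direction $e'$ gives $\alpha-\tilde\alpha=\delta\ip{\nu(x)}{e'}>0$.

\emph{Case (I) with $\nu(p)\ne e$.} By \eqref{eq:normals}, $p=R\nu(p)+ae$ and $\tilde p=R\nu(p)-ae$. Put $t=a\ip{e}{\nu(p)}>0$ and $b=|ae-t\nu(p)|>0$. At $p$,
\[
\alpha=\frac{R+t}{\sqrt{(R+t)^2+b^2}}>\frac{R-t}{\sqrt{(R-t)^2+b^2}}=\tilde\alpha ,
\]
and the inequality persists nearby.

\emph{Case (I) with $\nu(p)=e$.} Now $p=(R+a)e$, $\tilde p=(R-a)e$, and $\alpha\to1$ as $x\to p$. If $R<a$, then $\tilde\alpha\to-1$. If $R=a$, then $\tilde x=x-p$ and $\tilde\alpha\to0$. So let $R>a$. Then $p^*=(a-R)e$ and $\nu(p^*)=-e$, and \eqref{eq:cwmc} reads
\[
H(p)+\psi'(R+a)=H(p^*)+\psi'(R-a).
\]
Hence $H(p)\le H(p^*)$. Let $A_1,A_2$ be the second fundamental forms at $p,p^*$, viewed as forms on $e^\perp$. Near these points $\Sigma$ is parametrized by $z,z'\in e^\perp$ as
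\begin{align*}
x&=\bigl(a+R-\tfrac12A_1(z,z)\bigr)e+z+O(|z|^3),\\
y&=\bigl(a-R+\tfrac12A_2(z',z')\bigr)e+z'+O(|z'|^3).
\end{align*}
The quadratic part of $Z(x,y)$ is nonnegative, that is,
\[
RA_1(z,z)-|z|^2-RA_2(z',z')+|z'|^2+\frac a{2R}|z-z'|^2\ge0 .
\]
Taking $z=z'$ gives $A_1\ge A_2$, and comparing traces gives $A_1=A_2$. The inequality becomes
\[
(RA_1-I)(z+z',z-z')+\frac a{2R}|z-z'|^2\ge0\qquad\text{for all }z,z',
\]
which forces $A_1=I/R$. Thus $\nu(x)=e+z/R+O(|z|^2)$, and
\[
\Bigl|\nu-\frac xr\Bigr|=\frac{a|z|}{R(R+a)}+O(|z|^2),\qquad
\Bigl|\nu-\frac{\tilde x}{\tilde r}\Bigr|=\frac{a|z|}{R(R-a)}+O(|z|^2).
\]
For small $z\ne0$ the first quantity is the smaller one, which means that $\alpha>\tilde\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alex}]
Let $p$ be a contact point. The hypersurfaces $\Sigma$ and $\Sigma^*$ pass through $p^*$ with the same unit normal; in case (I) this follows from \eqref{eq:normals}. Write them as graphs of functions $f$ and $f^*$, in the direction of this normal, over a small ball $B$ about $p^*$ in the common tangent plane. Let $B^-=B\cap\{\ip{\cdot}{e}<a\}$. This is all of $B$ in case (I) and a half-ball in case (II).

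On $B^-$ we have $f-f^*\ge0$ by Lemma \ref{lem:reflect}(i). By Proposition \ref{prop:sign}, the graph of $f^*$ over $B^-$ has weighted mean curvature at most $\lambda$. Subtracting the two equations shows that $f-f^*$ is a supersolution of a linear uniformly elliptic equation with bounded coefficients. It vanishes at $p^*$ together with its gradient. By the strong maximum principle in case (I), and by Hopf's lemma in case (II), $f=f^*$ on $B^-$. Hence $x^*\in\Sigma$ and $D(x)=0$ for all $x\in\Sigma_+$ near $p$. By Proposition \ref{prop:sign}, these points satisfy $|x|\le R_0$.

Together with Lemma \ref{lem:contact}, this shows that $C=\{x\in\Sigma_+:x^*\in\Sigma\}$ is nonempty, open and closed in $\Sigma_+$, and contained in $\{|x|\le R_0\}$. By \eqref{eq:normals}, $x-ae$ is normal to $\Sigma$ along $C$. So $|x-ae|$ equals a constant $R$ on a component $C_0$ of $C$. Then $C_0$ is open and closed in the hemisphere $\partial B_R(ae)\cap\{\ip{\cdot}{e}>a\}$, and hence equals it. Thus $\Sigma$ contains this hemisphere and its reflection. Since $\Sigma$ is closed and connected, $\Sigma=\partial B_R(ae)$. Finally $(a+R)e\in C$ gives $a+R\le R_0$, so $\Sigma$ is standard.
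\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A stable hypersurface has index at most $1\le m-2$, so (i) implies (ii). Proposition \ref{prop:embed} shows that (ii) implies (iii), and Theorem \ref{thm:alex} shows that (iii) implies (iv). Standard spheres are stable by Section \ref{sec:prelim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Lemma \ref{lem:bounded}, $E$ is bounded. We use the following facts from the regularity theory for volume-constrained minimizers \cite{Morgan,Maggi,RCBM}. After a change on a null set, $\partial E=\Sigma\cup\mathcal S$, where $\Sigma$ is a smooth embedded hypersurface and $\mathcal S$ is closed. The set $\mathcal S$ is empty for $m\le6$ and has Hausdorff dimension at most $m-7$ otherwise. The area of $\Sigma$ in a ball of radius $t$ is at most $Ct^m$. Blow-ups of $E$ are perimeter-minimizing cones, and a point at which a blow-up is a half-space belongs to $\Sigma$. Local minimality gives a single constant value $\lambda$ of $H_\psi$ on $\Sigma$, with respect to the outer normal. It also gives $Q(f)\ge0$ for compactly supported $f$ on $\Sigma$ with $\int_\Sigma f\ds=0$.

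\emph{Step 1: $\mathcal S$ is empty.} Let $m\ge7$. Since $\mathcal H^{m-2}(\mathcal S)=0$, there are compactly supported Lipschitz functions $\eta_j:\Sigma\to[0,1]$ with $\eta_j\to1$ pointwise and $\int_\Sigma|\nabla\eta_j|^2\ds\to0$; see \cite{SZ}. Fix $\chi\in C_c^\infty(\Sigma)$ with $\int_\Sigma\chi\ds=1$. For a bounded, locally Lipschitz $f$ with $\nabla f\in L^2$, the functions
\[
f_j=\eta_jf-\chi\int_\Sigma\eta_jf\ds
\]
satisfy $Q(f_j)\ge0$. Taking $f=1$ and using Fatou's lemma gives $|A|\in L^2$. Dominated convergence then gives $Q(f)\ge0$ for every such $f$ with zero mean. If instead $Lf=0$, then
\[
Q(f)=\lim_jQ(\eta_jf)=\lim_j\int_\Sigma f^2|\nabla\eta_j|^2\ds=0 .
\]
The maps $\Phi_F$ and $x_F\wedge\nu_F$ are bounded, with gradients bounded by $C(1+|A|)$. So Proposition \ref{prop:key} holds on $\Sigma$.

Lemma \ref{lem:top} with $k=1$ gives a hyperplane $F=e^\perp$ with $\int_\Sigma\Phi_F\ds=0$. Then $Q(\Phi_F)\ge0$, so $x_F\wedge\nu_F=0$ on $\Sigma$. The distributional derivative of $1_E$ along every rotation field of $F$ therefore vanishes, and $E$ is invariant under $SO(F)$. Orbits off the axis $\R e$ have dimension $m-1$, so $\mathcal S$ lies on the axis.

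A blow-up at a point of the axis is an invariant minimizing cone, and for the same reason it is smooth off the axis. There its boundary is a union of cones $\{\ip{x}{e}=c|x_F|\}$, and such a cone is minimal only for $c=0$. So the blow-up is a half-space. Hence $\mathcal S=\emptyset$.

\emph{Step 2: $E$ is a ball.} For every $m\ge1$, we now know that $\partial E$ is smooth and compact. By Theorem \ref{thm:alex}, each component is a standard sphere. On an outermost component the outer normal of $E$ points out of the sphere, so $\lambda>0$. The sign of $\lambda$ then forces the same orientation on every component. Hence $E$ is a finite union of balls with disjoint closures.

If one of these balls is not contained in $\{|x|\le R_0\}$, it is centered and has radius greater than $R_0$. It then meets every ball bounded by a standard sphere, so it is the only one. Otherwise $q=|A|^2>0$ on $\partial E$. If there were two components, a nonzero locally constant function with zero mean would have $Q<0$. So $E$ is a single ball.
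\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
(a) Let $p$ be a critical point of $|x|^2$ and put $e=\nu(p)$, so that $x(p)\in\R e$. The function $f=\ip{e\times x}{\nu}$ satisfies $Lf=0$, $f(p)=0$ and $\nabla f(p)=0$. Suppose that $f\not\equiv0$. By Cheng \cite{Cheng}, at least two nodal lines cross at $p$, and on a sphere this forces at least three nodal domains. But $\Ind(\Sigma)\le1$, so $f$ is a first or second eigenfunction, and Courant's theorem allows at most two. Hence $f\equiv0$, that is, $e^\perp$ is a symmetry subspace.

If some critical point is mapped off $\R e$, we obtain a second axis of symmetry. The two rotation fields generate $\mathfrak{so}(3)$, so $x\wedge\nu\equiv0$ and $\Sigma$ is a centered sphere. Otherwise $x$ is an embedding by Lemma \ref{lem:embed}, and Theorem \ref{thm:alex} applies.

(b) Write $\overline\nabla\psi=hx$ and $\overline\nabla h=\ell x$, so that $h=\psi'/r$ and $\psi''=h+\ell r^2$. The hypothesis says that $h>0$ and $0\le\ell r^2\le h/3$ for $r>0$. Put
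\[
u=\ip{x}{\nu},\quad w=|x^\top|,\quad V=2+hr^2,\quad \mu=h+\psi'',\quad \varphi=V-\lambda u .
\]
Then $\nabla V=\mu x^\top$, and $Lu=\lambda-\mu u$ by Lemma \ref{lem:jacobi}. The weighted divergence of $x^\top$ is $\varphi$, so $\varphi$ has zero mean and $Q(\varphi)\ge0$. Expanding,
\begin{align*}
Q(\varphi)&=Q(V)+\lambda\int_\Sigma(V+\varphi)Lu\ds\\
&=\int_\Sigma\bigl[\mu^2w^2-(|A|^2+h+\ell w^2)V^2+\lambda^2V+\mu\varphi^2\bigr]\ds .
\end{align*}
As in \cite{BX}, the tensor $T=VA-\lambda I$ satisfies
\[
(|A|^2+h)V^2-\lambda^2V=|T|^2+h\varphi^2+h\lambda^2w^2,
\]
because $H=\lambda-hu$. Therefore
\begin{equation}\label{eq:Qphi}
Q(\varphi)=\int_\Sigma\bigl[(\mu^2-\ell V^2-h\lambda^2)w^2+\psi''\varphi^2-|T|^2\bigr]\ds .
\end{equation}
We have $\psi''\le\frac43h$, and integration by parts gives
\[
\int_\Sigma h\varphi^2\ds=\int_\Sigma\bigl[h\lambda A(x^\top,x^\top)-(\ell\varphi+h\mu)w^2\bigr]\ds .
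\]
Since $A=(T+\lambda I)/V$ and $hw^2\le V-2$, completing the square yields
\[
\tfrac43h\lambda A(x^\top,x^\top)-|T|^2\le h\lambda^2w^2\Bigl(\frac4{3V}+\frac{4(V-2)}{9V^2}\Bigr)\le\tfrac23h\lambda^2w^2 .
\]
Inserting these in \eqref{eq:Qphi}, we obtain
\[
Q(\varphi)\le\int_\Sigma\Bigl[\mu\bigl(\mu-\tfrac43h\bigr)+\ell\bigl(\tfrac43\lambda u-\tfrac43V-V^2\bigr)-\tfrac13h\lambda^2\Bigr]w^2\ds .
\]

At a point where $r$ attains its maximum $R$, we have $|\lambda|\ge2/R+h(R)R$. As $h$ is nondecreasing, $\lambda^2\ge8h(R)\ge8h$ on $\Sigma$. Hence
\[
\mu\bigl(\mu-\tfrac43h\bigr)\le\tfrac73h^2\le\tfrac7{24}h\lambda^2 .
\]
Since $V\ge2$, we also have
\[
\ell\bigl(\tfrac43\lambda u-\tfrac43V-V^2\bigr)\le\ell\bigl(\tfrac43|\lambda|r-\tfrac{20}3\bigr)\le\tfrac1{15}\ell r^2\lambda^2\le\tfrac1{45}h\lambda^2 .
\]
So $0\le Q(\varphi)\le-\frac7{360}\lambda^2\int_\Sigma hw^2\ds$. Thus $x^\top\equiv0$, and $\Sigma$ is a centered sphere.
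\end{proof}

\appendix
\section{Boundedness of local minimizers}\label{app}

We use the usual truncation argument; compare \cite{MP}.

\begin{lemma}\label{lem:bounded}
If $\psi$ is radial and convex, every local minimizer $E$ is bounded up to a null set.
\end{lemma}

\begin{proof}
We may assume $\psi\ge\psi(0)=0$. For a bounded set $U$ of finite perimeter,
\[
\int_U|\overline\nabla\psi|e^\psi dx\le\int_U\operatorname{div}\Bigl(e^\psi\frac x{|x|}\Bigr)dx\le P_\psi(U).
\]
So $e^\psi1_U$ has total variation at most $2P_\psi(U)$, and the Sobolev inequality gives
\begin{equation}\label{eq:iso}
P_\psi(U)\ge c\Vol_\psi(U)^{m/(m+1)},\qquad c=c(m)>0 .
\end{equation}
By intersecting with a suitable sequence of large balls, \eqref{eq:iso} extends to all sets of finite weighted volume.

Let $v(t)=\Vol_\psi(E\setminus B_t)$. This function is absolutely continuous and tends to $0$. Flowing $E$ along a fixed compactly supported vector field, we can add any small volume $s$, while the change in perimeter and the volume of the symmetric difference are at most $Cs$. For large $t$, do this with $s=v(t)$ and intersect the result with $B_t$. Local minimality gives, for almost every large $t$,
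\[
P_\psi(E;\R^{m+1}\setminus\overline{B_t})\le-v'(t)+Cv(t).
\]
Hence $P_\psi(E\setminus B_t)\le-2v'(t)+Cv(t)$. By \eqref{eq:iso}, $-v'\ge\frac c4v^{m/(m+1)}$ for almost every large $t$. So $v$ vanishes at some finite $t$.
\end{proof}

\end{document}
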